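# Positive harmonic functions for all finitely supported random walks on lamplighter groups, Baumslag–Solitar groups and lattices in Sol

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimal Martin boundary of every irreducible, finitely supported random walk on the lamplighter groups $\mathbb Z_m\wr\mathbb Z$, the groups $BS(1,m)$, and the polycyclic groups $\mathbb Z^d\rtimes\mathbb Z$ defined by hyperbolic matrices. No symmetry or isotropy is assumed. There is exactly one minimal harmonic function for each point of the two geometric boundaries, and it depends continuously on that point. The only other minimal function is the constant, which occurs precisely in the centered case. We obtain the corresponding classification of positive eigenfunctions.

## 1. Introduction

### The theorem

Let $N^+$ and $N^-$ be nontrivial locally compact abelian groups. Each carries a compatible invariant metric $|z-z'|$ with compact closed balls. Let $t$ be an automorphism of each such that, for some $\theta<1$,
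$$|tz|\le\theta|z|\ \text{ on }N^+,\qquad |t^{-1}z|\le\theta|z|\ \text{ on }N^-.$$
Let $A$ be a discrete cocompact subgroup of $N=N^+\times N^-$ with $tA=A$, and write $a=(a^+,a^-)$. We study
$$G=A\rtimes\mathbb Z,\qquad (a,s)(a',s')=(a+t^sa',s+s').$$
We call $s$ the *height*. The main examples are as follows.

| $G$ | $A$ | $N^+$ | $N^-$ |
|---|---|---|---|
| $F\wr\mathbb Z$, $F$ finite abelian | $F[u,u^{-1}]$ | $F((u))$ | $F((u^{-1}))$ |
| $BS(1,m)$, $m\ge2$ | $\mathbb Z[1/m]$ | $\mathbb R$ | $\mathbb Q_m$ |
| $\mathbb Z^d\rtimes\mathbb Z$, $t$ hyperbolic | $\mathbb Z^d$ | stable space | unstable space |

Let $\mu$ be a finitely supported probability measure whose support generates $G$ as a semigroup. Let $\rho$ be the minimum of $c\mapsto\sum\mu(a,s)e^{cs}$, attained at $c_*$. Then $\rho\le1$, with equality exactly when the height increment has mean zero.

A function $h$ is *$\lambda$-harmonic* if $\sum_g\mu(g)h(xg)=\lambda h(x)$. We normalize positive such functions by $h(e)=1$. The *$h$-process* starts at $e$ and has transition probabilities $\mu(x^{-1}y)h(y)/(\lambda h(x))$. Its law is $P^h$. A path $(a_n,s_n)$ *converges to* $\xi\in N^\pm$ if $s_n\to\pm\infty$ and $a_n^\pm\to\xi$.

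**Theorem.** *Let $\lambda\ge\rho$.*

1. *For every $\xi\in N^+\sqcup N^-$ there is exactly one normalized positive $\lambda$-harmonic function $h_\xi$ whose process converges to $\xi$ almost surely. For each $x$, the map $\xi\mapsto h_\xi(x)$ is continuous.*
2. *The minimal $\lambda$-harmonic functions are exactly the $h_\xi$ together with, when $\lambda=\rho$, the function $e^{c_*s}$.*

In particular, every positive harmonic function is uniquely of the form
$$h=\int_{N^+\sqcup N^-}h_\xi\,d\nu^h(\xi)+c,$$
where $\nu^h$ is a finite measure, $c\ge0$, and $c=0$ unless the height walk is centered.

**Corollary.** *Suppose the height has positive drift, and let $\nu$ be the law of the limit of the walk in $N^+$. Then $dg\nu/d\nu$ has a continuous version. For $\lambda=1$ and every $\xi\in N^+$,*
$$h_\xi(g)=\lim_{r\to0}\frac{g\nu(B(\xi,r))}{\nu(B(\xi,r))}.$$

### Previous results

Woess [W] classified the minimal harmonic functions of simple random walk with drift on Diestel–Leader graphs, which include Cayley graphs of lamplighter groups. Brofferio and Woess found the full Martin boundary of those walks [BW1]. They extended the classification of minimal functions to semi-isotropic walks [BW2]. Continuous analogues are known for the affine group [E], for Brownian motion on Sol [BSW], and for treebolic space [BSSW].

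For general finitely supported measures, the bounded harmonic functions are understood [K, LP], and nonconstant positive harmonic functions are known to exist [BE, AK]. The Poisson boundary identifies $h_\xi$ only for almost every $\xi$ on one side, and it is trivial for centered walks. Woess [W, (6.3)] pointed out that no classification was available for polycyclic groups of exponential growth. To my knowledge, the theorem is the first such classification for those groups, for $BS(1,m)$, and for general walks on lamplighter groups. It does not describe the nonminimal part of the Martin boundary.

The proof in [BW2] uses tree symmetries to show that minimal functions factor through one of two trees. This conclusion fails in general. If $\mu$ has fixed support and is close to $\delta_{(0,1)}$, a given lamp is finally off with probability close to one. Thus $\nu$ is not invariant under changing a lamp to the right of the walker. By the corollary, some $h_\xi$ with $\xi\in N^+$ depends on that lamp.

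### Method

We decompose paths by height. A *pinch* is, roughly, a height that the path crosses only a bounded number of times. Between pinches the walk has enough local time to spread its $A$-coordinate almost uniformly. In the centered case, a stretch of length $n$ between pinches has weight comparable to $q^{-n}/(n\log^2n)$, whatever $\xi$ is. This lets us exchange the upper parts of two paths converging to $\xi$, which proves uniqueness.

Reading crossings as a Markov chain in space is the Ray–Knight idea, as in [KKS]. Lemma 3(a) is an analogue of the Jain–Pruitt first-return estimate [JP]. Deducing uniqueness from the meeting of paths is in the spirit of [BCG], and the first argument of Section 8 is in the spirit of Margulis [M].

## 2. Preliminaries

We use the following standard facts of Martin theory [D].

- Every positive harmonic $h$ is a unique mixture of minimal functions, and $P^h$ is the corresponding mixture of laws.
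- If $h$ is minimal, shift-invariant events are $P^h$-trivial.
- If $h\ne h'$ are minimal, then $P^h\perp P^{h'}$, and $h'/h\to0$ along the $h$-process almost surely.

Irreducibility gives Harnack's inequality $h(xg)\le C^{\|g\|}h(x)$, where $\|g\|$ is word length.

Replace $\mu$ by $\lambda^{-1}e^{c_*s}\mu$ and $h$ by $e^{-c_*s}h$. The $h$-process is unchanged. From now on $\lambda=1$, and $\mu$ has mean height zero and mass at most one. We call the case of mass one **critical**, and the other case **subcritical**.

Use the maximum norm on $N$, scaled so that every point is at distance less than $1/4$ from $A$.

**Lemma 1 (digits).** *There is a finite set $D\subset A$, containing $0$, with the following property. If $i<i'$ and $|t^{-i}a^+|,|t^{-i'}a^-|\le1$, then $a=\sum_{i\le k<i'}t^kd_k$ with $d_k\in D$. Moreover, for $i<k<l<i'$, the partial sum $b$ over $[k,l)$ satisfies $|t^{-k}b^+|,|t^{-l}b^-|\le1$.*

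*Proof.* Put $b_i=0$ and $b_{i'}=a$. For intermediate $k$, choose $b_k\in A$ with $|t^{-k}(b_k-(a^+,0))|<1/4$. The elements $d_k=t^{-k}(b_{k+1}-b_k)$ lie in a fixed compact set. The partial sums are $b_l-b_k$. ∎

Consequently,
$$|t^{-i}a^+|,\ |t^{-i'}a^-|\le L\quad\Longrightarrow\quad\|(a,0)\|\le C\big(|i|+|i'|+\log(2+L)\big).\tag{1}$$

### A smoothing measure

For small $\delta>0$, let $\mathcal V^\pm$ be the compact neighborhood of the identity in $\widehat{N^\pm}$ defined by $|\chi(z)-1|\le\delta$ for $|z|\le1/\delta$. Let $\mathcal V$ be the image of $\mathcal V^+\times\mathcal V^-$ in the compact group $\widehat A$.

The restriction map $\widehat N\to\widehat A$ is a local isomorphism. Thus, for small $\delta$, lifts of successive iterates in $\mathcal V$ are compatible. If $\chi\circ t^s\in\mathcal V$ for all $i\le s\le i'$, then $\chi$ has a lift satisfying
$$\chi^+\circ t^i\in\mathcal V^+,\qquad\chi^-\circ t^{i'}\in\mathcal V^-.\tag{2}$$
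We choose $\delta$ so that the analogous statement also holds for $\mathcal V\mathcal V^{-1}$.

By compactness, there is a finite set $D_0\ni0$ on which every character outside the interior of $\mathcal V$ is nonconstant. Include in $D_0$ an element $d$ with $d^+\ne0$. Let $\beta$ be the law of the difference of two independent uniform elements of $D_0$. Then $\widehat\beta\ge0$, and $\widehat\beta\le e^{-\gamma}$ off $\mathcal V$ for some $\gamma>0$.

We may replace $\mu$ by $((\delta_e+\mu)/2)^{*r}$. Indeed, if $h$ is minimal for the new measure, then $\mu h$ is harmonic for it and at most $Ch$. Hence $\mu h=ch$, and necessarily $c=1$. So the positive harmonic functions are unchanged. The new process is a lazy version of the old one sampled every $r$ steps, so its limit is also unchanged.

We therefore assume
$$\mu=p_0\beta+\mu_1,\qquad p_0>0,\quad\mu_1\ge0,\quad\operatorname{supp}\mu_1\supset(D\times\{0\})\cup\{(0,\pm1)\}.$$
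Steps taken from $p_0\beta$ are called *marked*. They do not change the height.

Fix $R$ larger than all height increments and such that $\theta^R\le1/4$. Put $T=t^R$. It divides Haar measure on $N^+$ by some $q>1$. Since it preserves $A$, it multiplies Haar measure on $N^-$ by $q$. Define
$$\mathrm{Box}_n(r)=\{a\in A:|a^+|\le r,\ |T^{-n}a^-|\le r\}.$$
Volume comparison gives
$$c_rq^n\le\#\mathrm{Box}_n(r)\le C(1+r)^Cq^n.\tag{3}$$

**Lemma 2 (smoothing).** *Let $\zeta$ be a sum of independent variables, $m_s$ of which have law $t^s\beta$, for $0\le s<nR$. Put $p(a)=\Pr(\zeta=a)$ and, with a suitable constant $B$,*
$$\Pi=\prod_s(1+Be^{-\gamma m_s}),\qquad\Delta_S=\sum_{SR\le s<(n-S)R}e^{-\gamma m_s}.$$

*(a) $p(a)\le Cq^{-n}\Pi$.*

*(b) $p(a)\ge\frac12\max p-Cq^{-n}(\Pi-1)$ for $a\in\mathrm{Box}_n(1)$.*

*(c) Given $\varepsilon$ and $S$, there is $r>0$ such that, for $n>2S$ and $b\in\mathrm{Box}_n(r)$,*
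$$|p(a+b)-p(a)|\le Cq^{-n}\Pi\,\big(\varepsilon+\min(1,\Delta_S)\big).$$

*Proof.* We have $p(a)=\int\overline{\chi(a)}\prod_s\widehat\beta(\chi\circ t^s)^{m_s}\,d\chi$. Partition the integral according to the set $E=\{s:\chi\circ t^s\notin\mathcal V\}$.

Cover $\widehat A$ by $B$ translates of $\mathcal V$. The part with a given $E$ splits into $B^{|E|}$ sets. Within each, quotients of elements have all relevant iterates in $\mathcal V\mathcal V^{-1}$, so by (2) each has measure at most $Cq^{-n}$. This part therefore contributes at most $Cq^{-n}\prod_{s\in E}Be^{-\gamma m_s}$ in absolute value. Summing over $E$ proves (a).

If $E=\emptyset$ and $a\in\mathrm{Box}_n(1)$, then $\operatorname{Re}\chi(a)\ge1/2$ by (2). Since $p(0)=\max p$, this proves (b).

For (c), the sets $E$ meeting $[SR,(n-S)R)$ contribute at most $Cq^{-n}\Pi\min(1,\Delta_S)$. For the others, (2) and equicontinuity of compact sets of characters give $|\chi(b)-1|\le\varepsilon$ when $r$ is small. ∎

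## 3. Blocks and states

*Level $j$* consists of the heights in $[jR,(j+1)R)$. *Cut $j$* separates levels $j-1$ and $j$. A step belongs to the level where it starts. A step with increment $(a,k)$ taken at height $s$ has *charge* $t^sa$. For a list of steps, $\mathrm{wt}$ is the product of their weights and $\mathrm{ch}$ is the sum of their charges.

The *type* of a crossing of cut $j$ is its pair of initial and final heights, minus $jR$. A path from below the cut to above it has a *crossing sequence* $\sigma_j$, the ordered list of these types. Put $X_j=|\sigma_j|$. Let $o$ be the sequence consisting of the single type $(-1,0)$.

The *block* of a path over $[j,l)$ consists of its steps in those levels, in order, together with $\sigma_j$ and $\sigma_l$. Its *length* is $l-j$. Its *pieces* are the successive sojourns in these levels. The *lower part* at a cut $j\ge1$ of a path from $e$ is defined in the same way, using all levels below $j$.

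Adjacent blocks with the same crossing sequence at their common cut glue uniquely: follow one until it crosses that cut, then follow the other, and so on. Weights multiply. Since $A$ is abelian, charges add.

The *state* at cut $j$ is $V_j=(j,\sigma_j,a)$, where $a$ is the charge of the lower part. A block leads from $v=(j,\sigma,a)$ to $w=(l,\sigma',a')$ if it has these boundary sequences and charge $a'-a$. Let $Z(v,w)$ be the total weight of such blocks. Let $F(v)\le1$ be the total weight of lower parts with state $v$.

For $\eta\in N^+$, define
$$\|v\|_\eta=\max\{|\sigma|,\ |T^{-j}(a^+-\eta)|,\ |T^{-j}a^-|\}.$$
The number of states at a given cut with $\|v\|_\eta\le M$ is bounded in terms of $M$.

A *pinch system for $\eta$*, with parameter $M$, is a set of states containing all those with $\|v\|_\eta\le M$ and none with $\|v\|_\eta>2M$. Its members are *pinches*.

A state $v$ at cut $j$ is *$\eta$-admissible* if some block leads from it to a state $(l,\sigma',a')$ with $|\sigma'|=1$ and $|T^{-j}(a'^+-\eta)|<1/4$. This condition is open in $\eta$. Every state of a path converging to $\eta$ is $\eta$-admissible, as one sees by stopping the path when it first crosses a high cut.

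The *skeleton* of a block is obtained by forgetting the increments of its marked steps. The following quantities depend only on the skeleton.

- $\ell_i$ is the number of steps in level $i$, and $\Lambda_j=\sum_i4^{-|i-j|}\ell_i$.
- $m_s$ is the number of marked steps at height $s$. We form $\Pi$ and $\Delta_S$ as in Lemma 2. The product restricted to levels in $[j,l)$ is $\Pi_{[j,l)}$.
- $H$ is the highest level, measured from the bottom, visited before the last crossing of the bottom cut. It is zero if there is only one crossing.
- For a block over $[0,n)$, with $d_i=\min(i,n-i)$,
$$Y=\log(2+H)+\sum_i(1+d_i)^{-4}\ell_i.$$

A block is *sealed* if it never crosses its bottom cut after crossing its top cut.

Finally, put
$$K(n)=\frac1{(n+1)\log^2(n+2)},\qquad\kappa(n)=\begin{cases}q^{-n}K(n)&\text{in the critical case},\\ e^{-n}w_0^{2Rn}&\text{in the subcritical case},\end{cases}$$
where $w_0$ is the least positive value of $\mu_1$. The sequence $K$ is decreasing and summable, and $K(2n)\ge cK(n)$. Hence its convolution powers satisfy
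$$K^{*r}\le C_*^rK.\tag{4}$$

## 4. The critical height walk

In this section $\mu$ is critical. An *arch* is a block from $o$ to $o$ with no $o$ at an interior cut. Let $f_n$ be the total weight of arches over $[0,n)$, and let $\mathbb P_n$ be the normalized weight on them.

**Lemma 3.**

*(a) $f_n\sim cK(n)$ for some $c>0$.*

*(b) $(\mathbb E_n\ell_i^p)^{1/p}\le C_p(1+d_i)^2$ for $p\ge1$. The $\mathbb P_n$-probability of visiting level $0$ after level $L$ is at most $CL^{-1/4}$.*

*(c) For every $c>0$ there is $C$ such that, for $0<j_1<\dots<j_r<n$,*
$$\mathbb E_n\prod_ie^{-cX_{j_i}}\le C^{r+1}\frac{K(j_1)K(j_2-j_1)\cdots K(n-j_r)}{K(n)}.$$

*(d) For fixed $S$, the joint law of the blocks formed by the first $S$ and last $S$ levels converges in total variation to a product law.*

*Proof.* **A chain of crossing sequences.** Let $\tau$ be the first time the height walk is negative, and put $U(x)=x-E_xs_\tau$ for $x\ge0$. This function is positive, harmonic for the killed walk, and equal to $x+O(1)$.

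From $x$ in level $0$, optional stopping shows that level $n$ is reached before $\tau$ with probability $U(x)/(nR)+O(n^{-2})$. The types of first crossings of successive cuts form a finite Markov chain with positive transitions, so they mix exponentially fast. Stop at level $n-\lceil\sqrt n\rceil$, from which ruin before level $n$ has probability $O(n^{-1/2})$. The probability of reaching level $n$ before $\tau$ by a specified type is therefore
$$c_{\rm type}U(x)/n+O(n^{-3/2}),\qquad c_{\rm type}>0.\tag{5}$$

Given $\sigma$ at cut $0$, run independent excursions above the cut, conditioned on the types prescribed by $\sigma$. From the last entry point $x$, run the $U$-transform of the killed walk, which tends to $+\infty$. Call the resulting law $Q_\sigma$.

Let $U(\sigma)$ be $U(x)$ times the product of the probabilities of the conditioning events. Decomposing at cut $n$ shows that a block $\omega$ from $\sigma$ to $\sigma'$ has probability $\mathrm{wt}(\omega)U(\sigma')/U(\sigma)$. Thus $(\sigma_j)$ is a Markov chain, with kernel $Q$ say. If $\tau_o$ is its first positive hitting time of $o$, then $f_n=Q_o(\tau_o=n)$.

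Each conditioned excursion reaches level $n$ with probability $O(1/n)$. By (5), for some $c_0>0$,
$$g_n:=Q^n(o,o)=c_0/n+O(n^{-3/2}),\qquad r_{\sigma,n}:=Q^n(\sigma,o)-g_n=O(|\sigma|^{1/2}n^{-3/2}).\tag{6}$$
Here we used $\min(1,|\sigma|/n)\le(|\sigma|/n)^{1/2}$.

**Part (a).** The generating functions satisfy $g=1/(1-f)$. By (6), $\sum f_n=1$, and Karamata's Tauberian theorem gives $\bar f_n:=\sum_{k>n}f_k\sim1/(c_0\log n)$.

Now $f'=g'(1-f)^2$, and the coefficients of $g'$ are $c_0+O(n^{-1/2})$. Those of $(1-f)^2$ are absolutely summable and $O(1/n)$, because $f_n\le g_n$. Hence
$$(n+1)f_{n+1}=c_0\Big(\bar f_n^{\,2}-\sum_{k,l\le n<k+l}f_kf_l\Big)+O(n^{-1/2}).$$
Dropping the double sum gives $f_n\le CK(n)$. The double sum is then at most $CK(n)\sum_{k\le n}kK(k)=O(\log^{-4}n)$. This proves (a).

For $\sigma\ne o$, the generating function of $\tau_o$ under $Q_\sigma$ is $1+r_\sigma(1-f)$. Thus, for all $\sigma$,
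$$Q_\sigma(\tau_o=n)\le C|\sigma|^{1/2}K(n).\tag{7}$$

**Part (b).** By (7), for $L\le2n/3$ the $\mathbb P_n$-law of the first $L$ levels has density at most $CX_L^{1/2}$ with respect to $Q_o$.

Under $Q_o$, the number of visits to height $x$ is dominated by a geometric variable of mean $O(1+x)$. Also $X_{i+1}\le2\ell_i$. This gives the moment bound in the lower half. Reversing time and reflecting heights preserves the law of the height path of an arch, which gives the upper half.

Under $Q_o$, a return to level $0$ from level $L$ has probability $O(1/L)$, and $EX_L^2=O(L^2)$. Hölder's inequality gives the bound $CL^{-3/4}L^{1/2}$. Larger $L\le n$ follow by monotonicity.

**Part (c).** Choose $J$ so that every conditioned excursion stays below level $J$ with probability at least $e^{-c/2}$. Then $e^{-c|\sigma|/2}\le CQ_\sigma(\tau_o\le J)$. By (7),
$$E_{Q_\sigma}\big[e^{-cX_n/2};\tau_o>n\big]\le C|\sigma|^{1/2}K(n).$$
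Iterate this, using $x^{1/2}e^{-cx}\le Ce^{-cx/2}$.

**Part (d).** Fix $\sigma,\sigma'\ne o$. Blocks with at least three pieces traversing the whole strip have weight $O(n^{-3})$. For blocks with one traversing piece, use (5) for that piece. Each other piece has a limiting total weight, approached with error $O(1/n)$.

It follows that, for a constant $c_{\sigma'}$, both
$$r'_n=Q^n(o,\sigma')-c_{\sigma'}g_n\quad\text{and}\quad r''_n=Q^n(\sigma,\sigma')-c_{\sigma'}g_n$$
are $O(n^{-3/2})$. Decomposing at $\tau_o$, the generating function of transitions from $\sigma$ to $\sigma'$ avoiding $o$ is
$$r''-r'-c_{\sigma'}r_\sigma-r_\sigma r'(1-f).$$
Its coefficients are $(r_\sigma(1)r'(1)+o(1))f_n$. The first factor depends only on $\sigma$ and the second only on $\sigma'$. Thus the probabilities of pairs of end blocks converge to products. Part (b) gives tightness. ∎

**Lemma 4.** *There is $M_0\ge1$ such that, for fixed $\sigma,\sigma',p$,*
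$$\sum\mathrm{wt}\cdot(\Pi^2+\Pi Y^p)\le C_{\sigma,\sigma',p}K(n).\tag{8}$$
*The sum is over blocks of length $n$ from $\sigma$ to $\sigma'$ with $X_j>M_0$ at all interior cuts. Moreover, for every $M$,*
$$\lim_{S\to\infty}\sup_{n>2S}\Big[\mathbb E_n\Delta_S+\mathbb P_n(X_j\le2M\text{ for some }S\le j\le n-S)\Big]=0.\tag{9}$$

*Proof.* By adding a fixed level at either end where necessary, embed the blocks in arches. This changes weights by a constant factor.

Condition on the order and types of all crossings. The sojourns in individual levels are then independent. Level $j$ has at least $X_j/2$ sojourns. Each has probability bounded below of containing a marked step at every height of the level.

So the conditional mean of $e^{-\gamma m_s}$ in that level is at most $e^{-cX_j}$. The conditional mean of its factor in $\Pi^2$ is at most $1+Ce^{-cX_j}$. For $X_j>M_0$ this is at most $1+\varepsilon e^{-cX_j/2}$, with $\varepsilon$ arbitrarily small when $M_0$ is large.

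Expand the product and apply Lemma 3(c) and (4). This bounds the $\Pi^2$ term. Lemma 3(b) bounds all moments of $Y$, so Cauchy–Schwarz completes (8). Finally, Lemma 3(c) with $r=1$ bounds the expression in (9) by $C\sum_{j\ge S}K(j)$. ∎

## 5. The weight between pinches

Call a block *thick* if $X_i>2M$ at every interior cut. It then has no interior pinch. Let $\Gamma(v,w)$ be the weight of thick blocks from $v$ to $w$.

**Lemma 5 (lower bound).** *For each $M$ there are $J$ and $c>0$ with the following property. Suppose $v=(j,\sigma,a)$ is $\eta$-admissible, $w=(l,\sigma',a')$ has $F(w)>0$, both have $\|\cdot\|_\eta\le2M$, and $n=l-j\ge J$.*

- *In the critical case, the thick sealed blocks from $v$ to $w$ have weight at least $c\kappa(n)$.*
- *In the subcritical case, the sealed blocks have weight at least $ce^n\kappa(n)$, and $\Gamma(v,w)\ge c^n$.*

*Proof.* **End blocks.** Bounded subsets of $N^\pm$ have finite $1/4$-nets. By admissibility, there is therefore a finite list of blocks, depending only on $M$, containing one that starts with $\sigma$ at cut $0$, ends with a single crossing, and has charge $b_1$ with
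$$|T^{-j}(\eta-a^+)-b_1^+|\le1/2.$$
A lower part with state $w$ becomes a block starting with $o$ when we prepend steps $(0,1)$. So another finite list contains a block from $o$ to $\sigma'$, ending at cut $0$, whose charge $b_2$ satisfies
$$|T^{-l}a'^--b_2^-|\le1/2.$$
Extend these blocks by steps $(0,1)$ to a common large length $J_0$, and place them at the two ends of $[j,l)$. The middle strip has length $n'=n-2J_0$.

**Critical case.** Fill the middle with the skeleton of an arch satisfying
$$Y\le C_2,\qquad\Delta_S\le\varepsilon,\qquad X_i>2M\ \text{ for }S\le i\le n'-S.$$
By Lemma 3 and (9), we can fix $C_2$ so that, for any $\varepsilon$ and sufficiently large $S$, these skeletons have weight at least $f_{n'}/2$.

Subtract the end-block charges and the unmarked middle charge from $a'-a$, and call the remainder $b$. If $J_0$ and $J$ are large, contraction gives $|T^{-j}b^+|,|T^{-l}b^-|\le1$. Expand $b$ by Lemma 1.

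Insert two detours, one immediately before the arch and one immediately after it. Each has bounded length, returns to its starting height, and stays in $[j,l)$. We choose them so that together they:

- supply the digits of $b$ outside the middle strip;
- cross every interior cut within distance $J_0+S$ of an end more than $2M$ times;
- add $m+k$ marked steps at each middle height at distance $k<SR$ from the nearest end of the middle strip.

It remains for the marked steps of the middle strip to supply a prescribed charge. After translation, this charge lies in $\mathrm{Box}_{n'}(1)$. By (3), their sum takes at most $C(C_2+m)^Cq^{n'}$ values, with constants independent of $S$. Moreover $\sum_se^{-\gamma m_s}\le Ce^{-\gamma m}+\varepsilon$.

Choose $m$ large, then $\varepsilon$ small, then $S$, and finally $J$. Lemma 2(b) gives probability at least $cq^{-n'}$ for the prescribed charge. The resulting blocks are thick and sealed. The construction has bounded multiplicity because the detours have bounded length. This proves the critical bound.

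**Subcritical case.** Fill the middle with steps $(0,1)$, and insert one digit of the required remainder at each height of $[j,l)$. This gives a sealed block of weight at least $cw_0^{2Rn}$. Adding a bounded number of back-and-forth steps at each interior cut makes it thick. ∎

**Lemma 6 (upper bound).** *For sufficiently large $M$, the following hold for every $\eta$ and every pinch system for $\eta$. Let $w$ be a pinch at cut $l>j$.*

*(a) For a state $v$ at cut $j$,*
$$\sum\mathrm{wt}\cdot\log(2+H)\le C\kappa(l-j).$$
*The sum is over blocks from $v$ to $w$ without interior pinches. The constant depends only on $M$ and a bound for $\|v\|_\eta$.*

*(b) For $j,k,p\ge0$,*
$$\sum\mathrm{wt}\cdot\Lambda_j^p\le C_pe^{-ck}\kappa(l-j).$$
*The sum is over lower parts with state $w$, lowest level $-k$, and no pinch at cuts in $(j,l)$.*

*Proof.* Estimate the $N^+$-coordinate of an intermediate state from above, using $w$, and its $N^-$-coordinate from below. This gives
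$$\|V_i\|_\eta\le M/2+C\Lambda_i,$$
with $C$ independent of $M$. In (b) this holds for $j<i<l$. In (a) it holds for $j+k_0<i<l$, where $4^{-k_0}\|v\|_\eta\le2M$. The case $l-j\le k_0$ of (a) is immediate.

Absence of pinches thus forces $\Lambda_i>M_1:=M/(2C)$ in these ranges.

**Subcritical case.** Let $L$ be the number of steps. There are boundedly many pieces and $\mu$ has mass less than one. Hence $\sum\mathrm{wt}\cdot e^{cL}\le C$, with $c>0$ independent of $M$. We have $L\ge\Lambda_j$ and $2L\ge\sum_i\Lambda_i$. Also $L\ge H$ in (a) and $L\ge k$ in (b). Both statements follow when $M_1$ is large.

**Critical case: a skeleton estimate.** We claim that for large $M_1$, any fixed $\sigma,\sigma',p$, and $0\le k<n$,
$$\sum\mathrm{wt}\cdot\Pi_{[k,n)}\big(\Lambda_k+\log(2+H)\big)^p\le C(1+k)^CK(n-k).\tag{10}$$
Here the sum is over blocks from $\sigma$ to $\sigma'$ over $[0,n)$ with $\Lambda_i>M_1$ for $k<i<n$. The threshold for $M_1$ will not depend on $\sigma,\sigma',p$.

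Break the block at $0$, at $n$, and at all cuts with $X_i\le M_0$. Let $i_0$ be the last break at or before $k$, and let $i_1<\dots<i_r=n$ be the later breaks. For $g\ge1$, let $Y_g$ be the value of $Y$ on $[i_{g-1},i_g)$.

Let $Y_0$ be one plus the number of steps below cut $i_0$. That initial portion consists of boundedly many walks killed on leaving a strip of at most $k$ levels. So each weighted moment of $Y_0$ is polynomially bounded in $k$. The definitions give
$$\Lambda_{i_a}\le C\sum_g4^{-|a-g|}Y_g,\qquad\Lambda_k+\log(2+H)\le C(1+k)^4\sum_gY_g.$$

For each $1\le a<r$, some $g$ must therefore satisfy $Y_g\ge cM_12^{|a-g|}$. Assume $cM_1\ge2$. A given $g$ serves at most $C\log Y_g$ indices $a$, and none if $Y_g<cM_1$. Consequently, for any $L>1$,
$$1\le L^{1-r}\prod_{g=0}^r\Big(1+\frac{Y_g^{p'}}{cM_1}\Big),\qquad p'=1+C\log L.$$

Insert this inequality in (10), and use $(\sum_gY_g)^p\le(r+1)^p\sum_gY_g^p$. Apply (8) to each gap $[i_{g-1},i_g)$. Apart from the first gap, the last gap, and the gap carrying $Y_g^p$, each contributes at most
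$$L^{-1}(C+C_{p'}/M_1)K(i_g-i_{g-1}).$$
The constants here do not depend on $\sigma,\sigma',p$. The exceptional gaps contribute constant multiples of $K$.

Choose $L$, then $M_1$, so that the displayed coefficient is less than $1/(2C_*)$. Summing over the breaks by (4) proves (10). Part (a) follows from (10) and Lemma 2(a).

**Critical case, part (b).** Condition on the skeleton. Split the marked charge as $\zeta'+\zeta''$, coming from levels below $j$ and from levels in $[j,l)$ respectively. Then $|T^{-j}\zeta''^+|\le C\Lambda_j$, and every atom of $\zeta''$ has mass at most $Cq^{j-l}\Pi_{[j,l)}$.

Let $I$ be the number of levels below $j$ containing a marked step. We claim that
$$\sup_z\Pr\big(|T^{-j}\zeta'^+-z|\le C\Lambda_j\big)\le C\Lambda_j^Ce^{-cI}.\tag{11}$$
Choose one marked step in each of at least $I/2$ such levels of equal parity. With a fixed positive probability, each of these is independently a fair choice between $0$ and $d$. The corresponding vectors $T^{-j}t^sd^+$ increase in norm by a factor at least $4$ as we go down. After discarding $O(\log(2+\Lambda_j))$ of them, distinct subset sums differ by more than $2C\Lambda_j$. At most one outcome of the remaining fair choices can then lie in the given ball. This proves (11).

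Given the unmarked steps, the numbers of marked steps preceding them are independent geometric variables. Fix those in levels at least $j$. In the remaining variables, all $\Lambda_i$ are increasing and $e^{-cI}$ is decreasing. Harris's inequality says that an increasing and a decreasing function of independent variables are negatively correlated. We may thus replace $e^{-cI}$ by its mean, which is at most $e^{-c'(j+k)}$ because every level in $[-k,j)$ is visited.

Finally, prepend an arbitrary block from $o$ to $o$ over $[-k,0)$. These blocks have total weight $g_k\ge c/(1+k)$. The operation is injective, only increases the $\Lambda_i$, and does not change $\Pi_{[j,l)}$. By (10), the required sum is at most
$$C_p(1+j+k)^{C_p}e^{-c'(j+k)}\kappa(l-j).\qquad∎$$

We also need the two ends of a long thick block to decouple asymptotically.

**Lemma 7 (factorization).** *Assume the critical case and $M\ge M_0$. Fix states $v_1,v_2$ at the same cut. Let $w_i=(l_i,\sigma_i,a_i)$ vary so that $l_i\to\infty$, $|\sigma_i|\le2M$, and $a_i^+\to\xi$. Then*
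$$\Gamma(v_1,w_1)\Gamma(v_2,w_2)-\Gamma(v_2,w_1)\Gamma(v_1,w_2)=o\big(\kappa(l_1)\kappa(l_2)\big).$$

*Proof.* Translate the common cut to $0$. Write $\Gamma_n(\sigma,\sigma';a)$ for the weight of thick blocks of length $n$ and charge $a$. Only finitely many $\sigma,\sigma'$ are involved. By Lemma 2(a) and (8), $\Gamma_n\le C\kappa(n)$.

Fix $\varepsilon>0$. By Lemma 2(c), Lemma 4 and Cauchy–Schwarz, there is $r>0$ such that, for large $n$, changing $a$ by an element of $\mathrm{Box}_n(r)$ changes $\Gamma_n$ by at most $\varepsilon\kappa(n)$.

Take continuous functions $\psi^\pm:N^\pm\to[0,1]$ supported in the $r$-balls and equal to one on the $r/2$-balls. Average over shifts $b\in A$ with weights $\psi^+(b^+)\psi^-(T^{-n}b^-)$. By (3), the sum of these weights is $q^n/c_n$ with $c_n$ bounded. We obtain
$$\frac{\Gamma_n(\sigma,\sigma';a)}{\kappa(n)}=\frac{c_n}{K(n)}\sum_{\omega\ \rm thick}\mathrm{wt}(\omega)\,\psi^+(\mathrm{ch}(\omega)^+-a^+)\,\psi^-\big(T^{-n}(\mathrm{ch}(\omega)^--a^-)\big)+O(\varepsilon).$$

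Embed the blocks in arches as in Lemma 4. For large $S$, Lemma 3(b) lets us compute the first factor using only the first $S$ levels, and the second using only the last $S$ levels, with arbitrarily small error. By (9), we may likewise impose thickness only in these levels. Lemma 3(d) then gives, uniformly in $a$ for large $n$,
$$\Gamma_n(\sigma,\sigma';a)/\kappa(n)=c_n\,\phi_\sigma(a^+)\,\phi'_{\sigma'}(T^{-n}a^-)+O(\varepsilon),$$
where $\phi_\sigma$ and $\phi'_{\sigma'}$ are bounded and uniformly continuous.

In the application, the argument of $\phi_\sigma$ asymptotically depends only on the lower state, and that of $\phi'_{\sigma'}$ only on the upper state. The main terms therefore cancel. Let $\varepsilon\to0$. ∎

## 6. Conditioned paths

Call $h$ *upward* if the height of its process tends to $+\infty$ almost surely. Let $\tau_n$ be the first time the path reaches level $n$.

**Lemma 8.** *There is $M_2$, depending only on $\mu$, such that for every upward $h$, almost surely $|T^{-n}a_{\tau_n}^-|\le M_2$ infinitely often.*

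*Proof.* Put $z_n=|T^{-n}a_{\tau_n}^-|$ and
$$e_m=\sum_{\tau_m\le i<\tau_{m+1}}4^{\lfloor s_i/R\rfloor-m},\qquad\Sigma_n=\sum_{m<n}e_m.$$
Then $z_{m+1}\le z_m/4+Ce_m$, so $\sum_{m\le n}z_m\le C\Sigma_n$.

Consider the walk with $\mu$ normalized to mass one. From any starting point, the expected number of visits to level $m-k$ before crossing cut $m+1$ is $O(1+k)$. The expected remaining part of $e_m$ is thus uniformly bounded. The Markov property gives a uniform exponential moment for $e_m$, and hence $Ee^{c\Sigma_n}\le C^n$.

If the path stays in levels at least $-k$, then $\tau_n\le4^{n+k}\Sigma_n$. By (1) and Harnack's inequality, the value of $h$ at time $\tau_n$ is at most $C^{n+k}\Sigma_n^C$. Therefore, for a sufficiently large constant $L$,
$$P^h(\text{lowest level}\ge-k,\ \Sigma_n>Ln)\le C_ke^{-n}.$$
Apply Borel–Cantelli for each $k$. ∎

Fix $M\ge\max(1,M_0,M_2)$ large enough for Lemma 6, and take $J$ from Lemma 5.

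A *target* is a state $y=(n,\sigma,a)$ with $|\sigma|=1$, $|T^{-n}a^-|\le M$ and $F(y)>0$. Write $y^+=a^+$. A target belongs to every pinch system for $y^+$. Its lower parts are simply paths stopped at $\tau_n$. Let $P_y$ be their normalized weight.

Put $\pi_y(w)=Z(w,y)/F(y)$, with $Z(y,y)=1$. Under $P_y$, a lower part $\omega$ with state $w$ has probability $\mathrm{wt}(\omega)\pi_y(w)$.

For any pinch system for $y^+$, we have
$$\sum_{l\ge1}\ \sum_{w\text{ pinch at }l}\kappa(l)\pi_y(w)\le C(1+|y^+|)^C.\tag{12}$$
In the subcritical case, the terms at cut $l$ satisfy this bound with an extra factor $e^{-l}$.

To prove this, choose $b\in A$ with $|T^J(b-(y^+,0))|<1/4$. By Lemma 1, we can go from $e$ to $(b,-JR)$ in $O(\log(2+|y^+|))$ steps at nonpositive heights. Continue by the blocks of Lemma 5 from $(-J,o,b)$ to $w$. Here and below we omit states with $F(w)=0$, which never occur.

In the critical case these blocks are thick, so the resulting events are disjoint for distinct $w$. In the subcritical case they are disjoint for distinct $w$ at the same cut. This proves both assertions.

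**Lemma 9 (tightness).** *Statements (a) and (b) hold uniformly over targets with $y^+$ in a bounded set and with cut above $j\ge1$.*

*(a) The lowest level has an exponential tail, and*
$$E_y\big(\ell_j+\|V_j\|_{y^+}\big)^p\le C_pC^j,$$
*where $C$ does not depend on $p$.*

*(b) For fixed $j$, the highest level visited before the last crossing of cut $j$ is tight.*

*(c) For fixed $k$, $P_y(\text{lowest level}\ge-k)\to0$ as $|y^+|\to\infty$.*

*Proof.* Decompose at the first pinch after $j$, and compute $\Lambda_j$ in the lower part ending there. We have $\kappa(l-j)\le C^j\kappa(l)$. Lemma 6(b) and (12) give, also for $j=0$,
$$E_y[\Lambda_j^p;\ \text{lowest level}=-k]\le C_pe^{-ck}C^j(1+|y^+|)^C.$$
Since $\ell_j+\|V_j\|_{y^+}\le C\Lambda_j$, this proves (a). On the event in (c), $|y^+|\le C_k\Lambda_0$. Taking $p$ large proves (c).

For (b), let $v_0$ be the first pinch after $j$. Let $v_{i+1}$ be the first pinch at least $J$ levels above $v_i$, stopping when fewer than $J$ levels remain.

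The value of $H$ on the block from $V_j$ to $v_0$ is tight. Indeed, by (a) we may restrict $V_j$ to states of bounded size, and then Lemma 6(a) and (12) bound the mean of $\log(2+H)$.

Given the sequence $(v_i)$, the later blocks are independent. Each has interior pinches only in its first $J$ levels. By Lemma 6(a), its total weight, even with the factor $\log(2+H)$, is at most $C\kappa(\text{length})$.

We also have a matching lower bound from sealed blocks. In the critical case this is Lemma 5. In the subcritical case, Lemmas 5 and 6(a) show that, conditionally on $v_i$, the length of the next block has an exponential tail. For bounded lengths, the construction in Lemma 5 gives thick sealed blocks of weight bounded below.

Thus, conditionally on all earlier blocks, the next block has uniformly tight $H$ and is sealed with probability bounded below. Once the path crosses the top of a sealed block, it never again crosses cut $j$. Every earlier, unsealed block has length $1+H$. The level in (b) is therefore at most $j+J$ plus a sum of a tight number of uniformly tight variables. ∎

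**Proposition 10.** *Let $y_n$ be targets whose cuts tend to infinity, with $y_n^+\to\xi$. A subsequence of $P_{y_n}$ converges on cylinder events. Every such limit is $P^h$ for a positive harmonic $h$ whose process converges to $\xi$.*

*Proof.* The law $P_y$ is the Doob transform by the weight of first-passage paths to $y$. This function is harmonic away from the top level. Harnack's inequality and finite support give subsequential limits that are positive harmonic functions.

Lemma 9(a) with large $p$ gives $P_{y_n}(\ell_j>2^j)\le C2^{-j}$. This estimate and the bound on the lowest level pass to the limit, since their violations are witnessed in finite time. The $h$-process cannot remain in a bounded range of heights, because its transition probabilities are bounded below. So $h$ is upward.

Given $\varepsilon$, choose $j$ large, and then choose $L$ by Lemma 9(b). With $P_{y_n}$-probability at least $1-\varepsilon$, the path stays above cut $j$ after $\tau_L$ and has $\ell_i\le2^i$ for all $i\ge j$. Its $N^+$-coordinate after $\tau_L$ then stays within $C2^{-j}$ of $y_n^+$. This bound also passes to the limit, which proves convergence to $\xi$. ∎

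**Proposition 11.** *If $h$ is minimal and upward, its process converges to a deterministic $\xi\in N^+$. There are targets $y_n$, with cuts tending to infinity and $y_n^+\to\xi$, such that at every cut the law of the lower part under $P_{y_n}$ converges in total variation to its law under $P^h$.*

*Proof.* Let $y_n$ be the terminal state of the $h$-process stopped at $\tau_n$. Let $\mathcal G_n$ be generated by $y_n$ and the subsequent path. These $\sigma$-fields decrease. Their intersection consists of shift-invariant events modulo null sets, so it is trivial.

Given $\mathcal G_n$, the stopped path has law $P_{y_n}$. Its lower part at a fixed cut eventually equals that of the full path. Reverse martingale convergence, in its dominated form, shows that almost surely the $P_{y_n}$-probability of each lower part converges to its $P^h$-probability. There are countably many lower parts, so the convergence holds in total variation.

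Fix such a path for which Lemma 8 also holds, and retain only the $y_n$ that are targets. The lowest level is tight under these laws, so Lemma 9(c) shows that $y_n^+$ is bounded. Pass to a convergent subsequence and apply Proposition 10. ∎

## 7. Uniqueness

**Proposition 12.** *At most one minimal harmonic function has a process converging to a given $\xi\in N^+$.*

*Proof.* Suppose $h_1\ne h_2$ are two such functions, with laws $P_1,P_2$.

Under $P_i$, a lower part $\omega$ with state $v$ has probability $\mathrm{wt}(\omega)u_i(v)$ for some function $u_i$. Indeed, replacing $\omega$ by another lower part with the same state does not change the position after the last crossing. The lower parts generate the path $\sigma$-field, and $P_1\perp P_2$. The likelihood-ratio martingale therefore gives
$$V_j\in\mathcal S_i\text{ eventually, }P_i\text{-a.s.},\qquad\mathcal S_1=\{u_1>u_2\},\quad\mathcal S_2=\{u_2>u_1\}.\tag{13}$$

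Use the pinch system $\mathcal P=\{v:\|v\|_\xi\le3M/2\}$. For each $h_i$, take targets $y_n$ from Proposition 11. Define a pinch system $\mathcal P_n$ for $y_n^+$ as follows. At cuts $j$ where $|T^{-j}(y_n^+-\xi)|\le M/2$, use $\mathcal P$. At other cuts, use $\{\|v\|_{y_n^+}\le M\}$. At each fixed cut, $\mathcal P_n$ eventually agrees with $\mathcal P$.

Call $h_i$ *free* if its process has finitely many pinches with positive probability. In that case, for some $j$, it has no pinch after $j$ with positive probability. Lemma 6(b) then gives $c>0$ such that, for every $S$,
$$\liminf_n\sum_{l>S}\ \sum_{w\in\mathcal P_n\text{ at }l}\kappa(l)\pi_{y_n}(w)\ge c.\tag{14}$$
The subcritical form of (12) rules this out. Thus free functions occur only in the critical case.

If $h_i$ is free, (14) and Lemma 5 give, for each $\xi$-admissible pinch $v$ at a cut $j$,
$$P_i(V_j=v,\ X_l>2M\text{ for all }l>j)\ge cF(v)q^j.$$
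These events are disjoint. Hence
$$\sum_j\ \sum_{v\text{ admissible pinch at }j}F(v)q^j<\infty.\tag{15}$$

Fix $v_*=(1,o,a)$ with $|T^{-1}(a-(\xi,0))|<1/4$. This is an admissible pinch, and $F(v_*)>0$ by Lemma 1. There are three cases.

### Case A: neither function is free

Run the two processes independently. For large $n$, let $j_i(n)$ be the last pinch cut of process $i$ at or below $n$, and let $l_i(n)$ be its first pinch cut at or above $n+J$. Put
$$L_i=l_i-j_i,\qquad\delta_i=\min(n-j_i,\ l_i-n).$$

In the critical case, call $n$ *good* if $\delta_1\le L_2$ and $\delta_2\le L_1$. There are infinitely many good $n$. To see this, suppose $\delta_2(n)>L_1(n)$. Then
$$\delta_1(n+1)\le L_1(n)\le\delta_2(n)-1\le L_2(n+1).$$
So one type of failure cannot be followed immediately by the other. Neither type can persist forever, since $\delta_i$ vanishes at pinches of process $i$.

At a good $n$, the crossed lengths $l_2-j_1$ and $l_1-j_2$ are at least $J$ and have sum $L_1+L_2$. One of them is at most $2\min(L_1,L_2)$. Let $v_i,w_i$ be the states at $j_i,l_i$. Lemma 5 and the doubling property of $K$ give
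$$\kappa(L_1)\kappa(L_2)\le C\,\Gamma(v_1,w_2)\Gamma(v_2,w_1).\tag{16}$$

In the subcritical case, Lemmas 5 and 6(a) show that the probability of consecutive pinches at cuts $j,l$ is at most $Ce^{-(l-j)}$. Thus the $L_i(n)$ are tight. Call $n$ good if both are bounded by a suitable large constant. With positive probability there are infinitely many good $n$, and (16) again holds.

Fix a large integer $n_0$. For a pinch $v\in\mathcal S_i$ at a cut at least $n_0$, let $\alpha_i(v)$ be the weight of lower parts ending at $v$ whose pinches from cut $n_0$ onward all lie in $\mathcal S_i$. For a pinch $w\in\mathcal S_i$ at cut $l$, put
$$\alpha_i^*(w)=u_i(w)\,P_i(\text{all later pinches lie in }\mathcal S_i\mid V_l=w).$$

There are at most $J$ pinches between $v_i$ and $w_i$. By Lemma 6(a) and (4), the possible intervening blocks have weight at most $C\kappa(L_i)$. A union bound over the quadruples arising at good $n$, followed by (16), now gives for all large $n_0$
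$$c\le\Big[\sum_{v,w}\alpha_1(v)\Gamma(v,w)\alpha_2^*(w)\Big]\Big[\sum_{v,w}\alpha_2(v)\Gamma(v,w)\alpha_1^*(w)\Big].$$

Each term in the first bracket is the $P_2$-probability of an event on which the pinches from cut $n_0$ onward switch exactly once from $\mathcal S_1$ to $\mathcal S_2$, at the pair $(v,w)$. These events are disjoint. By (13), their total probability tends to zero as $n_0\to\infty$. The same holds for the second bracket, a contradiction.

### Case B: $h_1$ is free and $h_2$ is not

Let $a_j$ be the inner sum in (15), and put $b_l=q^{-l}\sum u_2(w)$, summed over pinches at $l$. Then $\sum a_j<\infty$. Also $\sum_wF(v_*)\Gamma(v_*,w)u_2(w)\le1$, so Lemma 5 gives $\sum K(l)b_l<\infty$.

With probability tending to one, process 2 has consecutive pinches at cuts $j\le n<l$. By Lemma 6(a), for large $n$,
$$\sum_{j\le n<l}a_jK(l-j)b_l\ge c.$$
Average over $n\in[m,2m)$. The terms with $l-j\ge m/2$ have $K(l-j)\le CK(l)$, so their contribution tends to zero. Every other pair lies in $I_m=[m/2,3m]$ and is counted at most $l-j$ times. Since $nK(n)$ is bounded, we obtain
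$$\Big(\sum_{j\in I_m}a_j\Big)\Big(\sum_{l\in I_m}K(l)b_l\Big)\ge\frac c{\log^2m}.$$
Put $m=2^k$, take square roots, and sum over large $k$. The left side converges by Cauchy–Schwarz, whereas the right side diverges. This is a contradiction. The case with the indices exchanged is the same.

### Case C: both functions are free

Write $\pi_n^i$ for the function $\pi_{y_n}$ associated with $h_i$. Choose $S_n\to\infty$ slowly. In the following sums, $w$ ranges over the corresponding pinches at cuts above $S_n$. By (14) and Lemma 5, there is $c_1>0$ such that, for large $n$,
$$\sum_wF(v_*)\Gamma(v_*,w)\pi_n^i(w)\ge c_1.$$

Let $\varepsilon<c_1/2$. By (13), there are a cut $S>1$ and disjoint finite sets $E_1,E_2$ of states at $S$ with $P_i(V_S\in E_i)\ge1-\varepsilon$. Cutting the thick blocks at $S$ gives
$$\sum_{v\in E_i}\sum_wF(v)\Gamma(v,w)\pi_n^i(w)\ge c_1-\varepsilon-o(1).$$

Multiply these two inequalities and exchange the upper endpoints by Lemma 7. The total error is $o(1)$ by (12). After the exchange, the product is at most
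$$P_1(V_S\in E_2)\,P_2(V_S\in E_1)+o(1)\le\varepsilon^2+o(1).$$
Thus $(c_1-\varepsilon)^2\le\varepsilon^2$, a contradiction. ∎

## 8. Proof of the theorem and corollary

Let $h$ be minimal. Height increments are bounded and invariant events are trivial. So the height of its process almost surely tends to $+\infty$, almost surely tends to $-\infty$, or almost surely visits some height infinitely often.

Consider the last alternative, and let $a\in A$. At a point $x$ of height $s$, we have $ax=x\cdot t^{-s}a$. By Harnack's inequality, $h(ax)/h(x)$ does not tend to zero along the process. The translate $h(a\,\cdot)$ is also minimal up to normalization, so it is proportional to $h$. Write $h(ax)=\chi(a)h(x)$, where $\chi:A\to(0,\infty)$ is a homomorphism.

By (1) and Harnack's inequality, $|\log\chi(na)|=O(\log n)$. Hence $\chi=1$. Thus $h$ depends only on height, and it is minimal for the walk on $\mathbb Z$. Its translates by $\mathbb Z$ are comparable to it, so it is an exponential.

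Since $\mu$ is centered, a harmonic exponential exists only in the critical case, and then it equals $1$. Conversely, in the critical case the height process of $1$ is recurrent. Almost all its minimal components must therefore satisfy the last alternative, so $1$ is minimal.

Every upward minimal function has a process converging to a point of $N^+$, by Proposition 11. Conversely, given $\xi\in N^+$, choose $a_n\in A$ with $|T^{-n}(a_n-(\xi,0))|<1/4$. By Lemma 1, the states $(n,o,a_n)$ are targets. Proposition 10 gives a harmonic function whose process converges to $\xi$.

Almost every minimal component of any such function has the same property. By Proposition 12, the function is therefore minimal and unique. This is $h_\xi$.

Proposition 10 now shows that $P_{y_n}\to P^{h_\xi}$ for every sequence of targets with cuts tending to infinity and $y_n^+\to\xi$. If $\xi_k\to\xi$, approximate each $P^{h_{\xi_k}}$ by such a target law and take a diagonal sequence. This gives $h_{\xi_k}\to h_\xi$ pointwise.

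Reversing the height and exchanging $N^+$ with $N^-$ treats the downward functions. Undoing the normalization of Section 2 proves the theorem.

For the corollary, the height of the unconditioned walk tends to $+\infty$. So the measure representing the constant function $1$ is carried by $N^+$, and it equals the limit law $\nu$. Starting the walk at $g$ gives
$$g\nu(B)=\int_Bh_\xi(g)\,d\nu(\xi).$$
The support of $\nu$ is thus $G$-invariant. It is all of $N^+$, because the projection of $A$ is dense. Continuity of $h_\xi(g)$ now gives the stated limit at every $\xi$. ∎
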